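# The Critical Line of the One-Dimensional Contact Process with Fast Diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical rate $\lambda_c$ of the one-dimensional contact process depends on the diffusion rate $D$. This dependence has been described by empirical fits, by one-loop field theory, and by Konno's rigorous bounds $cD^{-1/3}\le\lambda_c-1\le CD^{-1/3}$. In this work we prove that
$$\lambda_c(D)=1+\theta_c\,(4/D)^{1/3}+O(D^{-4/9}),$$
where $\theta_c$ is the Mueller–Tribe critical point of the Langevin equation of directed percolation. We also obtain the scaling function of the stationary density in the crossover region. The proof rests on two constructions: 1) a corrected local density, which obeys the Langevin drift in every lattice configuration up to a small error, and 2) a screened average, which smooths a density while preserving its drift inequality. Together they compare the lattice and the continuum uniformly in time.

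## I. Introduction

The contact process (CP), introduced by Harris [1], is the basic model of a transition into an absorbing state [2]. In its diffusive version, each site $i\in\mathbb Z$ is active ($\xi_i=1$) or inactive ($\xi_i=0$), and the system evolves in continuous time by three rules:

1. An inactive site becomes active at rate $\frac\lambda2(\xi_{i-1}+\xi_{i+1})$.
2. An active site becomes inactive at rate 1.
3. Each pair of neighboring sites swaps states at rate $D$.

Starting from the full lattice, the density $\rho_t$ decreases to a limit $\bar\rho(\lambda,D)$, which is nondecreasing in $\lambda$. By self-duality, $\bar\rho$ is also the survival probability from one site. There are two phases:

a) **Absorbing phase:** $\bar\rho=0$ for $\lambda<\lambda_c(D)$.

b) **Active phase:** $\bar\rho>0$ for $\lambda>\lambda_c(D)$.

Several studies have addressed the critical line. Da Silva, Venites Filho, Fernandes and Gomes [3] simulated the model with swap probability $\gamma\in[0,1]$ and fitted the Belehradek function $\lambda_c\approx2.33(\gamma+0.16)^{-0.19}$. Dantas, de Oliveira and Stilck [4] estimated the large-$D$ crossover exponent from series and finite systems. Messer and Hinrichsen [5] obtained $\lambda_c-1\sim D^{-1/3}$ from simulations and from a one-loop treatment of a coarse-grained Langevin equation.

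On the rigorous side, Durrett and Neuhauser [6] proved that $\lambda_c\to1$. Konno [7] proved that $D^{1/3}(\lambda_c-1)$ stays between two positive constants. The leading amplitude is known in dimensions $d\ge3$ [8,9], and an explicit lower bound is known for $d=2$ [10]. In one dimension, to our knowledge, even the convergence of $D^{1/3}(\lambda_c-1)$ had not been proved.

In this study we prove that convergence, identify the limit, and bound the error by a power of $D$. A scaling limit on finite time intervals, such as that of Mueller and Tribe [11] for the long-range CP, would not by itself suffice, because $\lambda_c$ concerns infinite times. We prove pointwise inequalities between generators instead.

Section II introduces the continuum equation. Section III develops the two constructions. Section IV states and proves the theorems, and Section V concludes.

## II. Mean-field approximation and scaling arguments

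Swaps conserve the number of particles, so for every $D$,
$$\frac{d\rho_t}{dt}=(\lambda-1)\rho_t-\lambda\,\mathbb E[\xi_0\xi_1].\tag{1}$$
Hence $\lambda_c\ge1$, and factorizing the pair term gives $\lambda_c=1$. The shift away from 1 is caused by fluctuations.

To describe them, consider the equation
$$\partial_tw=w''+\theta w-w^2+\sqrt w\,\dot B,\tag{2}$$
where $\dot B$ is space-time white noise. Initial data are always continuous, nonnegative, compactly supported and not identically zero. We use two published facts, quoted in the normalization of [12].

* Equation (2) has a jointly continuous nonnegative weak solution, which is unique in law and strong Markov. Its support stays bounded on bounded time intervals [13,14].
* There is $\theta_c\in(0,\infty)$, independent of the initial data, such that $w$ reaches $0$ in finite time almost surely if $\theta<\theta_c$, and survives with positive probability if $\theta>\theta_c$ ([13], Theorem 1).

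Write $\langle f,v\rangle=\int fv\,dz$ and define
$$\mathcal F(\theta)=\sup_{w_0}\frac{\mathbb P(w\text{ survives})}{2\langle w_0,1\rangle}.$$
Then $\mathcal F=0$ below $\theta_c$ and $\mathcal F>0$ above it. For $\theta>\theta_c$ the extinction probability equals $\mathbb E e^{-2\langle w_\infty,w_0\rangle}$, where $w_\infty$ has the upper invariant law [15]. Thus $\mathcal F$ is the stationary density of (2).

We will work with the rescaled equation
$$\partial_tu=Du''+au-su^2+\sqrt{2su}\,\dot B.\tag{3}$$
Put $\Omega=(4s^4/D)^{1/3}$. If $w$ solves (2) with $\theta=a/\Omega$, then $u(t,z)=(\Omega/s)\,w(\Omega t,z\sqrt{\Omega/D})$ solves (3). The mass $\mu_t=\langle u_t,1\rangle$ equals $2s/\Omega$ times that of $w$, so
$$\sup_{u_0}\frac{\mathbb P(u\text{ survives})}{\mu_0}=\Big(\frac{4s}D\Big)^{1/3}\mathcal F\Big(\frac a\Omega\Big).\tag{4}$$

**Lemma 1.** We have $\mathbb E\mu_t\le e^{at}\mu_0$, and $\mu_t\to\infty$ almost surely on survival. Also $\mathcal F(\theta)\le\max(\theta,0)$.

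*Proof.* The mass has drift at most $a\mu_t$ and quadratic variation $2s\mu_t\,dt$. This gives the first claim.

Let $\eta'=s\eta^2-a\eta$ with $\eta(0)>\max(a,0)/s$. Then $\eta$ blows up in finite time, and until then $e^{-\eta(t)\mu_t}$ is a bounded submartingale. Hence $\mathbb P(\text{extinction})\ge e^{-\eta(0)\mu_0}$. The second claim follows from the Markov property and Lévy's zero-one law, and the third from (4). ∎

Heuristically, the CP should behave like (3) with $a=\lambda-1$ and $s=1$; compare [5]. The rest of the paper proves this.

## III. Methods

Fix $\Theta>0$ and set
$$\delta=D^{-1/9},\qquad r=\delta^{-4},\qquad\kappa=\delta^5.$$
These choices give $r^2/D=\kappa r=D\kappa^2=\delta$. We assume throughout that
$$0\le\alpha:=\lambda-1\le2\Theta\delta^3,\qquad|a|\le(2\Theta+1)\delta^3,\qquad\tfrac12\le s\le2,$$
and that $D$ is large. Constants $C$ and $O(\cdot)$ depend only on $\Theta$. Lattice configurations are finite.

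Let $L=DS+L_0$ be the lattice generator, where $S$ generates swaps and $L_0$ generates flips (rules 1 and 2). A transition has rate $\nu$ and changes an observable $W$ by $\Delta W$. With $\phi(x)=e^{-x}-1+x\ge0$,
$$Le^{-W}=e^{-W}\Big(-LW+\sum\nu\,\phi(\Delta W)\Big).\tag{5}$$
We write $\mathcal L$ for the Itô drift under (3). Define
$$H_{a,s}(f,v)=D\langle f',v'\rangle-a\langle f,v\rangle+s\langle f^2,v\rangle+s\langle f,v^2\rangle .$$
Let $\tilde H_{a,s}$ be the same expression with $v^2$ replaced by $\omega(v)=\phi(v)+\phi(-v)$.

We call $f$ *flat* if $0\le f\le\delta$ and $|f'|\le\kappa f$. A *test function* is a nonnegative $C^2$ function that decays exponentially together with its first two derivatives.

The next lemma is a form of duality with an error term [16,17]. The general idea of adding a corrector to a test function is also classical [18].

**Lemma 2.** Let $X,Y$ be independent processes and let $\Phi(x,y)$ be bounded. Suppose that the drift of $\Phi$ in $x$ is at most $\Gamma(x,y)$, and that its drift in $y$ is at least $\Gamma(x,y)$. Suppose also that $\mathbb E|\Gamma|$ is locally bounded in time when one or both arguments evolve. Then for all $T$,
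$$\int_0^T\mathbb E\Phi(X_t,Y_0)\,dt\le\int_0^T\mathbb E\Phi(X_0,Y_t)\,dt.$$

*Proof.* Put $I(t,t')=\mathbb E\Phi(X_t,Y_{t'})$ and $\bar\Gamma(t,t')=\mathbb E\Gamma(X_t,Y_{t'})$. Then
$$I(t,0)+\int_0^{t'}\bar\Gamma(t,\tau)\,d\tau\le I(t,t')\le I(0,t')+\int_0^t\bar\Gamma(\tau,t')\,d\tau.$$
Set $t'=T-t$ and integrate over $t\in[0,T]$. Both double integrals cover the same triangle, so they cancel. ∎

### A. First method: a corrected local density

Let $k$ be the convolution of $1_{[-1/2,1/2]}$ with $(\pi r\cosh(\cdot/r))^{-1}$. Then $k$ is even, $k(x)\asymp r^{-1}e^{-|x|/r}$, and $|k^{(n)}|\le Cr^{-n}k$ for $n\le4$. For $z\in\mathbb R$ write $k_i=k(i-z)$, so that $\sum_ik_i=\int k=1$.

Let $N_i=\sum_{j\le i}\xi_j$, and let $\zeta$ be a random integer with law $(k_i)$. Define
$$\rho(z)=\sum_ik_i\xi_i,\qquad A(z)=\sum_ik_i\xi_i\xi_{i+1},\qquad V(z)=\operatorname{Var}N_\zeta .$$
For $0\le b\le1/D$, the corrected density is
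$$g=\rho-bV.$$
The role of $V$ is to exchange the count $A$ of adjacent pairs for $\rho^2$ in the drift.

We first bound $V$ and its jumps. We have $V=\sum_{i,j}G_{ij}\xi_i\xi_j$, where
$$G_{ij}=\mathbb P(\zeta\ge i\vee j)\,\mathbb P(\zeta<i\wedge j),\qquad G_{ij}-G_{i+1,j}=k_i\big(1_{i\ge j}-\mathbb P(\zeta\ge j)\big).$$
The exponential tails of $k$ give
$$0\le G_{ij}\le Cr\,(k_i\wedge k_j),\qquad|G_{i+1,j}-G_{ij}|\le C\,(k_i\wedge k_j).\tag{6}$$
For the second bound with $j\le i$, use $\mathbb P(\zeta<j)\le Crk_j$ if $j\le z$, and $k_i\le Ck_j$ otherwise. The case $j>i$ is symmetric.

Put $e_i=rk_i+r\sum_j(k_i\wedge k_j)\xi_j$. Then $e_{i\pm1}\le Ce_i$, and
$$\sum_i\xi_ie_i\le Cr^2\rho,\qquad e_i\le Cr\,e^{-|i-z|/2r}.\tag{7}$$
For the first bound, sum over whichever of $i,j$ is farther from $z$. For the second, use $k_i\wedge k_j\le\sqrt{k_ik_j}$.

It follows that $V\le Cr^2\rho$, and so
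$$(1-C\delta)\rho\le g\le\rho\le1.\tag{8}$$
By (6), the jump $J=\Delta g$ satisfies
$$J=\begin{cases}\pm k_i+O(e_i/D)&\text{for a flip at }i,\\ \pm(k_{i+1}-k_i)+O\big(e_i/(rD)\big)&\text{for a swap of }i,i+1.\end{cases}\tag{9}$$

**Lemma 3.** For every configuration and every $z$,
$$Lg=Dg''+\alpha g-2bD\rho^2-(\lambda-2bD)A+2\lambda bP+O(\delta^4\rho),\tag{10}$$
where $0\le P\le C\sum_i\xi_i\xi_{i+1}e_i$.

*Proof.* Let $\Lambda$ denote the second difference with unit step.

*Swaps.* Clearly $S\rho=\Lambda\rho$. A swap of $i,i+1$ changes only $N_i$, and does so by $d_i=\xi_{i+1}-\xi_i$. Thus
$$S(N_iN_j)=N_id_j+N_jd_i+1_{i=j}\,d_i^2 .$$
On the other hand,
$$N_{i+1}N_{j+1}+N_{i-1}N_{j-1}-2N_iN_j=N_id_j+N_jd_i+\xi_i\xi_j+\xi_{i+1}\xi_{j+1}.$$
Inserting both in $V=\sum k_iN_i^2-\sum k_ik_jN_iN_j$ gives
$$(S-\Lambda)V=-2A+\rho(z)^2+\rho(z+1)^2-\sum_ik_i^2d_i^2=-2A+2\rho^2+O(\rho/r).$$
Since $V=\frac12\sum k_ik_j(N_i-N_j)^2$, we have $|V^{(4)}|\le Cr^{-4}V$. The same bound holds for $\rho$. Hence $D\Lambda g=Dg''+O(\delta^7\rho)$.

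*Flips.* With $n_i=\frac12\xi_i(\xi_{i-1}+\xi_{i+1})$, the flip rate and the drift at $i$ are
$$\nu_i=\xi_i+\tfrac\lambda2(\xi_{i-1}+\xi_{i+1})-\lambda n_i,\qquad L_0\xi_i=\tfrac\lambda2\Lambda\xi_i+\alpha\xi_i-\lambda n_i.\tag{11}$$
So $L_0\rho=\alpha\rho-\lambda A+O(\rho/r)$.

Put $P=\sum G_{ij}n_i\xi_j$, which satisfies the stated bound by (6). Summation by parts and (6)–(7) give
$$L_0V=2\sum_{i,j}G_{ij}\xi_jL_0\xi_i+\sum_iG_{ii}\nu_i=2\alpha V-2\lambda P+O(r\rho).$$
Finally $b\alpha V=O(\delta^4\rho)$ and $br\le\delta^5$. Adding the contributions proves (10). ∎

### B. Second method: a screened average

A linear average does not preserve a lower bound of the form $Dg''+ag-sg^2$ on the drift, because the average of $g^2$ exceeds the square of the average. We use a nonlinear average that does.

Let $g\ge0$ be any bounded, continuous, integrable function, and write $g_x=g(x)$. Set
$$c=(s+\delta)\delta^4,\qquad m=m(x,y)=\int_x^yg,\qquad E=e^{-cm}.$$
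For a function $Y(x,y)$, define
$$[Y](z)=\frac{\kappa^3}2\int_{-\infty}^zdx\int_z^\infty dy\;e^{-\kappa(y-x)}\,Y(x,y).$$
Then $[1]=\kappa/2$. For a function $J$ of one variable,
$$\Big[\int_x^yJ\Big]=\tfrac\kappa2e^{-\kappa|\cdot|}*J.\tag{12}$$
The screened average is
$$\Psi=[(1-E)/c],\qquad\text{so that}\qquad[Em]\le\Psi\le[m].$$

Let $p(z)=\kappa\int_z^\infty e^{-\kappa(y-z)-cm(z,y)}dy$, and let $q(z)$ be its mirror image on the left of $z$. Both lie in $(0,1]$. Direct integration gives
$$\Psi=\frac{\kappa(1-pq)}{2c},\qquad[Eg_y]=\frac{\kappa^2q(1-p)}{2c},\qquad[Eg_xg_y]=\frac{\kappa^3(1-p)(1-q)}{2c^2},\tag{13}$$
and the mirror formula for $[Eg_x]$. Consequently
$$[E(g_x+g_y)]=\kappa\Psi-\frac c\kappa[Eg_xg_y]\le\kappa\Psi.\tag{14}$$
Moreover,
$$\Psi'=[E(g_y-g_x)],\qquad\Psi''=\frac{\kappa^2}{2c}\big(2\kappa-(\kappa+cg)(p+q)\big).\tag{15}$$
In particular $\Psi\in C^2$ and $|\Psi'|\le\kappa\Psi$.

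If $g$ is a test function, we also have $\Psi''=[E(g'_y-g'_x)]-c[E(g_y-g_x)^2]$. Therefore
$$\Big[E\int_x^y(Dg''+ag-sg^2)\Big]=D\Psi''+\mathcal R,\tag{16}$$
where
$$\mathcal R=cD\,[E(g_y-g_x)^2]+a[Em]-s\Big[E\int_x^yg^2\Big].$$

Finally we cut off large values. Choose a smooth concave $\chi$ that is the identity on $[0,\delta^2]$, is constant on $[2\delta^2,\infty)$, and has $|\chi''|\le C\delta^{-2}$. Then
$$0\le\chi(t)-t\chi'(t)\le\delta^{-2}\chi(t)^2,\qquad t^2\chi'(t)\le\chi(t)^2.\tag{17}$$
The last bound holds because $\chi(t)/t\ge\frac12(1+\chi'(t))\ge\sqrt{\chi'(t)}$ for $t\le2\delta^2$. We call $f=\chi(\Psi)$ the *screened field* of $g$. By (17) it is flat.

**Lemma 4.** We have $\chi'(\Psi)\,(D\Psi''+\mathcal R)\ge Df''+(a-C\delta^4)f-(s+C\delta)f^2$.

*Proof.* Put $Q=[E(g_x^2+g_y^2)]$. If $Y$ vanishes at $y=z$, integration by parts gives $[Y]=\kappa^{-1}[\partial_yY]$. Applying this to $Y=E\int_z^yg^2$ and adding the mirror image yields
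$$\Big[E\int_x^yg^2\Big]\le Q/\kappa.$$

Applying it in the same way to $Y=E\,m(z,y)$ yields
$$[Em]\ge\kappa^{-1}[E(g_x+g_y)(1-cm)].$$
Now use (14), the Cauchy–Schwarz inequality and $[Em^2]\le2\Psi/c$ to get
$$0\le\Psi-[Em]\le\frac{cQ}{2\kappa^2}+\frac2\kappa\sqrt{cQ\Psi}.$$
Hence
$$|a|\,(\Psi-[Em])\le C\delta^{-3}Q+C\sqrt{Q\Psi}\le\delta^{-4}Q+C\delta^4\Psi.$$

Next, $(1-p)(1-q)\le(1-\sqrt{pq})^2\le(1-pq)^2/(4pq)$. Since $cD\kappa=s+\delta$, (13) gives
$$2cD\,[Eg_xg_y]\le(s+\delta)\Psi^2/(pq).$$
Insert these estimates in $\mathcal R$. The terms in $Q$ cancel, because $cD-s/\kappa=\delta^{-4}$. What remains is
$$\mathcal R\ge(a-C\delta^4)\Psi-(s+\delta)\Psi^2/(pq).$$
Wherever $\chi'(\Psi)\ne0$, we have $pq=1-2c\Psi/\kappa\ge1-C\delta$. Multiply by $\chi'(\Psi)$, and use (17), $|a|\delta^{-2}\le C\delta$ and $f''\le\chi'(\Psi)\Psi''$. ∎

## IV. Results

**Theorem 1 (critical line).** There are constants $C,D_0$ such that for all $D\ge D_0$,
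$$\big|\lambda_c(D)-1-\theta_c(4/D)^{1/3}\big|\le CD^{-4/9}.$$

**Theorem 2 (stationary density).** For each $\Theta>0$ there are $C,D_0$ such that the following holds. If $D\ge D_0$, $0\le\theta\le\Theta$ and $\lambda=1+\theta(4/D)^{1/3}$, then with $\delta=D^{-1/9}$,
$$(1-C\delta)\,\mathcal F(\theta-C\delta)\le(D/4)^{1/3}\,\bar\rho(\lambda,D)\le(1+C\delta)\,\mathcal F(\theta+C\delta).\tag{18}$$

Theorem 1 follows from Theorem 2. Take $\Theta=\theta_c+1$ and $\theta=\theta_c\pm2C\delta$, and use the monotonicity of $\bar\rho$ in $\lambda$.

We prove the two sides of (18) separately. In each case we screen the system that is to be shown the more active.

### A. Upper bound on the density

**Proposition 5.** Let $f$ be the screened field of a solution $u$ of (3). For every test function $v$,
$$\mathcal Le^{-\langle f,v\rangle}\le e^{-\langle f,v\rangle}H_{a-C\delta^4,\,s+C\delta}(f,v).$$

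*Proof.* Put $h(z,z')=[E\,1_{x<z'<y}](z)$. By (12),
$$0\le h\le\kappa/2,\qquad\int h\,dz\le1,\qquad\int h\,u(z')\,dz'=[Em]\le\Psi.$$
The quadratic variation of $m$ is $2sm\,dt$. By Itô's formula and (16), $\Psi(z)$ therefore has drift $D\Psi''+\mathcal R-sc[Em]$ and martingale part $\int h(z,z')\sqrt{2su(z')}\,B(dt,dz')$.

To justify this, apply Itô's formula to a spatial mollification of $u$. By (15) and the definition of $\mathcal R$, the resulting identity contains no derivative of $u$. It passes to the limit because $u$ is jointly continuous, with bounded support on bounded time intervals.

Passing from $\Psi$ to $f=\chi(\Psi)$ adds the Itô term $s\chi''(\Psi)\int h^2u$. This term vanishes unless $\delta^2\le\Psi\le2\delta^2$, and there its size is at most $C\kappa\le C\delta f^2$. Also $sc\chi'(\Psi)[Em]\le C\delta^4f$. Lemma 4 now gives
$$\mathcal Lf\ge Df''+(a-C\delta^4)f-(s+C\delta)f^2.$$
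By the Cauchy–Schwarz inequality, half the quadratic variation rate of $\langle f,v\rangle$ is
$$s\int u(z')\Big(\int v\,\chi'(\Psi)\,h\,dz\Big)^2dz'\le s\langle\chi'(\Psi)\Psi,v^2\rangle\le s\langle f,v^2\rangle.$$
Itô's formula for the exponential completes the proof. ∎

**Proposition 6.** Let $g$ be the corrected density with $b=(\lambda-C_0\delta)/(2D)$, where $C_0$ is a sufficiently large constant. For every flat $f$,
$$Le^{-\langle f,g\rangle}\ge e^{-\langle f,g\rangle}H_{\alpha+C\delta^4,\,1-C\delta}(f,g).$$

*Proof.* Since $f$ is flat and $\kappa r=\delta$,
$$\langle k_i,f\rangle=(1+O(\delta))f(i),\qquad\langle k_i,f^2\rangle=(1+O(\delta))f(i)^2,\qquad\langle e_i,f\rangle\le Cr^2f(i).$$
Hence $2\lambda b\langle P,f\rangle\le C\delta\langle A,f\rangle$.

By (9), a flip at $i$ changes $W=\langle f,g\rangle$ by $\pm(1+O(\delta))f(i)$. Drop the nonnegative swap terms in (5), and use (11) and $f\le\delta$. This gives
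$$\sum\nu\,\phi(\Delta W)\ge\frac{1-C\delta}2\sum_i\nu_if(i)^2\ge(1-C\delta)\langle f^2,g\rangle-C\delta\langle A,f\rangle.$$
The constants so far do not depend on $C_0$. By (10), $-LW$ contains the term $C_0\delta\langle A,f\rangle$, which absorbs both errors involving $A$. The remaining terms give the claim, by (8). ∎

*Proof of the upper bound in (18).* Take $s=1-C_1\delta$ and $a=(\theta+C_2\delta)\Omega$, with $C_1$ and then $C_2$ large. The bound in Proposition 5 is then at most the bound in Proposition 6. Also $|H(f,g)|\le C_D\sum_i\xi_i$ with $C_D$ depending on $D$, and the mean particle number grows at most exponentially. So Lemma 2 applies with $X=u$, $Y=\xi$ and $\Phi=e^{-\langle f(u),g(\xi)\rangle}$.

Start the lattice from the active interval $[-n,n]$, and write $\xi(t)$ for its state. On one side,
$$\mathbb E\Phi(u_t,\xi(0))\ge\mathbb P(u_t\equiv0).$$

On the other side, take $\mu_0<1$. By (12), $\Psi(u_0)\le\kappa/2<\delta^2$, so $f(u_0)=\Psi(u_0)$ and
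$$e^{-c\mu_0}\mu_0\le\langle f(u_0),1\rangle\le\mu_0.$$
Thus $W=\langle f(u_0),g\rangle\le\mu_0$, and $e^{-W}\le1-(1-\mu_0)W$. As $n\to\infty$, $\mathbb E\xi_i(t)\uparrow\rho_t\ge\bar\rho$. By (8),
$$\limsup_{n\to\infty}\mathbb E\Phi(u_0,\xi(t))\le1-(1-\mu_0)e^{-c\mu_0}(1-C\delta)\,\bar\rho\,\mu_0.$$

In Lemma 2, divide by $T$, and let $n\to\infty$ and then $T\to\infty$. We obtain
$$\mathbb P(u\text{ survives})/\mu_0\ge(1-\mu_0)e^{-c\mu_0}(1-C\delta)\,\bar\rho.$$
Let $\mu_0\to0$ and use (4). ∎

### B. Lower bound on the density

Now take $b=\lambda/(2D)$. Since $P\ge0$, (8) and (10) give
$$Lg\ge Dg''+a_1g-s_1g^2,\qquad a_1=\alpha-C\delta^4,\quad s_1=1+C\delta.\tag{19}$$
Let $f$ be the screened field of this $g$, built with the parameters $(a_1,s_1)$. Put $\hat f=f/(1+C_3\delta)$, where $C_3$ is a sufficiently large constant. This field is also flat.

**Proposition 7.** For every test function $v$,
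$$Le^{-\langle\hat f,v\rangle}\le e^{-\langle\hat f,v\rangle}\tilde H_{\alpha-C\delta^4,\,1+C\delta}(\hat f,v).$$

*Proof.* **Jumps of $\Psi$.** For each transition put $\Delta m=\int_x^yJ$ and $Z=[E|\Delta m|]$. By (7) and (9), $|\Delta m|\le2$. Since $\Delta\Psi=[E(1-e^{-c\Delta m})/c]$, we get
$$\Delta\Psi\ge[E\Delta m]-c[E(\Delta m)^2],\qquad(\Delta\Psi)_\pm\le e^{2c}[E(\Delta m)_\pm],\tag{20}$$
where the subscripts $\pm$ denote positive and negative parts.

For flips, (7)–(9) and (11) give $\int|J|\le1+C\delta$ and $\sum_{\rm flips}\nu J_\pm\le(1+C\delta)g$. By (12) and $[Em]\le\Psi$,
$$Z\le\delta^5,\quad\int Z\le1+C\delta,\quad\sum_{\rm flips}\nu Z\le C\Psi,\quad\sum_{\rm flips}\nu(\Delta\Psi)_\pm\le(1+C\delta)\Psi.\tag{21}$$

A swap of $i,i+1$ changes the configuration at rate at most $D(\xi_i+\xi_{i+1})$. By (9),
$$|\Delta m|\le C\,k(i-x)+C\,k(i-y)+\frac C{rD}\int_x^ye_i\le C\delta^4.$$
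Thus $\sum_{\rm swaps}\nu|\Delta m|\le CD(g_x+g_y)+Crm$. By (12) and (14),
$$Z\le C\delta^9,\qquad\int Z\le C\Big(\kappa+\frac rD\Big)\le C\delta^5,\qquad\sum_{\rm swaps}\nu Z\le C(D\kappa+r)\Psi\le C\delta^{-4}\Psi.\tag{22}$$

Summing over both types of transition,
$$\sum\nu\,[E(\Delta m)^2]\le C\Psi,\qquad\sum\nu\,(\Delta\Psi)^2\le C\delta^5\Psi.\tag{23}$$

**Drift.** By (16), (19), (20) and (23),
$$L\Psi\ge D\Psi''+\mathcal R-C\delta^4\Psi.$$
Since $|\Delta\Psi|\le C\delta^5$, the Taylor remainder in $L\chi(\Psi)$ vanishes unless $\delta^2/2\le\Psi\le3\delta^2$. There it is at most $C\delta^5\le C\delta f^2$, by (23). Lemma 4 gives
$$L\hat f\ge D\hat f''+(\alpha-C\delta^4)\hat f-(1+C\delta)\hat f^2.\tag{24}$$

**Fluctuations.** By the mean value theorem, $\Delta f=\beta\,\Delta\Psi$, where $0\le\beta\le1$ and $\beta\le\chi'(\Psi)+C\delta^31_{\Psi\le3\delta^2}$. Hence $\beta\Psi\le(1+C\delta)f$.

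For flips, (21) and the choice of $C_3$ give
$$\int|\Delta\hat f|\le1,\qquad\sum_{\rm flips}\nu(\Delta\hat f)_\pm\le(1+C\delta)\hat f.$$
As $\phi$ is convex and $\phi(0)=0$, Jensen's inequality yields
$$\phi(\langle\Delta\hat f,v\rangle)\le\langle(\Delta\hat f)_+,\phi(v)\rangle+\langle(\Delta\hat f)_-,\phi(-v)\rangle.$$
So flips contribute at most $(1+C\delta)\langle\hat f,\omega(v)\rangle$ to the sum in (5).

For swaps, $\int|\Delta\hat f|\le\varepsilon:=C\delta^5$. We have $\phi(x)\le\phi(-|x|)$, and $\phi(-\varepsilon x)\le\varepsilon^2\phi(-x)$ for $x\ge0$. Jensen's inequality then yields
$$\phi(\langle\Delta\hat f,v\rangle)\le\varepsilon\,\langle|\Delta\hat f|,\phi(-v)\rangle.$$
By (22), swaps contribute at most $C\delta\langle\hat f,\omega(v)\rangle$. Insert these bounds and (24) in (5). ∎

The term $\omega(v)$ grows exponentially, and the continuum density is unbounded. We match this term by taking a logarithm. Put
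$$K(x)=\frac{e^{-|x|/\sqrt D}}{2\sqrt D},\qquad\sigma=K*u,\qquad v=\log(1+\sigma).$$
Then $v$ is a test function, and $\omega(v)=\sigma^2/(1+\sigma)$.

**Proposition 8.** Let $u$ solve (3) with $a\ge0$ and $s\ge1$. For every flat $f$,
$$\mathcal Le^{-\langle f,v\rangle}\ge e^{-\langle f,v\rangle}\tilde H_{a,\,s-C\delta}(f,v).$$

*Proof.* Let $\sigma^\pm(z)=\int_0^\infty e^{-t}u(z\pm t\sqrt D)\,dt$. Then $\sigma=(\sigma^++\sigma^-)/2$ and $\sqrt D\,\sigma'=(\sigma^+-\sigma^-)/2$. By Jensen's inequality,
$$K*u^2\ge\tfrac12\big((\sigma^+)^2+(\sigma^-)^2\big)=\sigma^2+D\sigma'^2.$$
The Itô term of the logarithm is nonpositive, so
$$\mathcal Lv\le\frac{D\sigma''+a\sigma-s\sigma^2-sD\sigma'^2}{1+\sigma}\le Dv''+av-s\,\omega(v).$$

Since $K*f\le\delta$, half the quadratic variation rate of $\langle f,v\rangle$ is
$$s\Big\langle u,\Big(K*f-K*\frac{f\sigma}{1+\sigma}\Big)^2\Big\rangle\ge s\langle u,(K*f)^2\rangle-2s\delta\langle f,\omega(v)\rangle.$$
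Flatness and $D\kappa^2=\delta$ give
$$K*f^2-(K*f)^2\le f^2\int K(x)\big(e^{\kappa|x|}-1\big)^2dx\le C\delta\,K*f^2.$$
Hence $\langle u,(K*f)^2\rangle\ge(1-C\delta)\langle\sigma,f^2\rangle\ge(1-C\delta)\langle v,f^2\rangle$. Itô's formula completes the proof. ∎

*Proof of the lower bound in (18).* Take $s=1+C_1\delta$ and $a=(\theta-C_2\delta)\Omega$, with $C_1$ and then $C_2$ large. If $a\le0$, there is nothing to prove, by Lemma 1.

Otherwise the bound in Proposition 7 is at most the bound in Proposition 8. Also $|\tilde H(\hat f,v)|\le C_D\langle u,1\rangle$, because $v$, $|v'|$ and $\omega(v)$ are all at most $\sigma$. So Lemma 2 applies with $X=\xi$, $Y=u$ and $\Phi=e^{-\langle\hat f(\xi),v(u)\rangle}$.

Again start the lattice from $[-n,n]$. By (8) and (12), $\mathbb E\hat f(\xi(t))\le\rho_t$ at every point. Since $\int v(u_0)\le\mu_0$,
$$\mathbb E\Phi(\xi(t),u_0)\ge1-\rho_t\mu_0.$$

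As $n\to\infty$, $\liminf\hat f(\xi(0))\ge c_*$ at every point, for some $c_*>0$ independent of that point. Moreover $\sigma\le\mu_t$ and $\int\sigma=\mu_t$, so concavity gives $\int v(u_t)\ge\log(1+\mu_t)$. By Fatou's lemma,
$$\limsup_{n\to\infty}\mathbb E\Phi(\xi(0),u_t)\le\mathbb E(1+\mu_t)^{-c_*}.$$
By Lemma 1, the right side tends to the extinction probability as $t\to\infty$.

Lemma 2 therefore gives $\bar\rho\,\mu_0\ge\mathbb P(u\text{ survives})$ for every $u_0$. Equation (4) completes the proof of Theorem 2. ∎

### C. Comparison with earlier descriptions

Theorem 1 replaces the two constants in Konno's bounds [7] by the single limit
$$\lim_{D\to\infty}D^{1/3}\big(\lambda_c(D)-1\big)=4^{1/3}\theta_c.$$
It also proves a quantitative form of the decay with mobility observed in [3]. For a suitable constant $C$ and all large $D$,
$$\lambda_c(D')<\lambda_c(D)\qquad\text{whenever }D'\ge D+CD^{8/9}.$$
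Indeed, the two leading terms then differ by more than the sum of the errors.

In [3] there are on average $\gamma$ swaps per reaction attempt. If the two kinds of update are interleaved at random, this is the present model with $D=\gamma(1+\lambda)$, and $\gamma$ may exceed 1. Theorem 1 then reads
$$\lambda_c=1+\theta_c\,(2/\gamma)^{1/3}+O(\gamma^{-4/9}).$$

No Belehradek function has this behavior. The fitted one falls below the bound $\lambda_c\ge1$ near $\gamma=86$, so it can only be an interpolation over a limited range. The mean-field formula $\lambda_c=1-D$ of [3] comes from an added growth term, which is absent from the exact equation (1).

Our theorems are asymptotic. They do not test the accuracy of the fit on $0\le\gamma\le1$, and they do not treat the schedule of alternating full sweeps used in the simulations of [3].

## V. Conclusions

We compared the diffusive contact process with the Langevin equation of directed percolation in both directions, using generator inequalities that hold in every configuration. The comparison gives the exact leading amplitude of the critical line, $\lambda_c=1+\theta_c(4/D)^{1/3}+O(D^{-4/9})$. It also shows that the rescaled stationary density converges to $\mathcal F(\theta)$ at every continuity point of $\mathcal F$.

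The proof identifies the amplitude in terms of $\theta_c$ but does not evaluate $\theta_c$, and we do not claim that the error exponent $4/9$ is optimal. Whether $\lambda_c(D)$ decreases at every $D$ is not settled here.
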